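\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}
\title[Minimizing cones over spheres]{Area-minimizing hypercones over nonequatorial spheres, with applications to the spherical Bernstein problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $k\ge2$ and every sufficiently large multiple $n$ of $k$, we construct an embedded minimal hypersphere in $S^n$ which is not an equator and whose cone minimizes area in $\R^{n+1}$. Hence a singular area-minimizing hypersurface can be bi-Lipschitz equivalent to a hyperplane. It also follows that the spherical Bernstein problem has a negative answer for a set of dimensions of density one.

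{\bf Keywords:} area-minimizing cones, minimal hyperspheres, Leray--Schauder degree.

{\bf AMS Subject Classifications:} 49Q05, 53A10, 53C42.
\end{abstract}
\maketitle

\section{Introduction}
We look for closed embedded hypersurfaces $\Sigma$ of the unit sphere $S^n\subset\R^{n+1}$ such that
\begin{equation}\label{P}
\left\{\begin{array}{l}
\Sigma \text{ is minimal and diffeomorphic to } S^{n-1},\\
\Sigma \text{ is not an equator},
\end{array}\right.
\end{equation}
together with the condition
\begin{equation}\label{M}
C(\Sigma)=\{rx:\ r\ge0,\ x\in\Sigma\}\quad\text{is area-minimizing in }\R^{n+1}.
\end{equation}
Minimizing cones model the singular points of area-minimizing hypersurfaces. So \eqref{P}, \eqref{M} ask for a singular point that topology cannot detect.

Whether \eqref{P} has a solution is Chern's spherical Bernstein problem. There is none for $n=3$, by a theorem of Almgren \cite{Al}. Hsiang \cite{H} found solutions for $n=4,5,6,7,8,10,12,14$, and Tomter \cite{T} for all even $n\ge4$. Hsiang and Sterling \cite{HS} found solutions whose cones are stable. These constructions reduce \eqref{P} to an ordinary differential equation, and we know of no example with $n\ge9$ odd.

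The classical examples for \eqref{M} are cones over isoparametric hypersurfaces, see \cite{BDG,L,FK,TZ}, and none of these links is a sphere. Ilmanen and White \cite{IW} proved a sharp density bound for minimizing cones with a noncontractible side, and noted that it was unknown whether a nonflat minimizing hypercone can have a sphere as its link. We are not aware of a later answer. Here we show that it can.

Our argument resembles the method used by Amadori and Gladiali \cite{AG} for $-\Delta u=|x|^\alpha F(u)$. That method has three steps, and we adapt the second. A power substitution gives a problem in which the dimension is only a parameter. Differentiating the reduced equation gives an explicit eigenfunction, which decides degeneracy along each spherical harmonic. A change of index and the Leray--Schauder degree then give new solutions. Our substitution is quadratic, like theirs for $\alpha=2$, and we send the dimension parameter to infinity.

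Fix $k\ge2$ and let
\[
n=kp,\qquad d=\frac{k(k+1)}2-1,\qquad M_n=\{X\in\R^{k\times p}:\ |X|^2=n\}.
\]
We identify $\R^d$ with the traceless symmetric $k\times k$ matrices, with scalar product $\tr(EF)$. The group $O(k)$ acts on it by conjugation. We parametrize $S^n$ minus two poles by $M_n\times\R$ and introduce a variable $\xi\in\R^d$ as follows:
\begin{equation}\label{cov}
(X,\eta)\mapsto\Big(\frac{X}{\sqrt n\cosh t},\tanh t\Big),\qquad t=\frac{\eta}{\sqrt n},\qquad \xi=\frac{XX^T-pI}{2\sqrt p}.
\end{equation}

\begin{proposition}\label{p:red}
Let $S$ be a hypersurface in a fixed bounded subset of $\R^d\times\R$. For $p$ large, its preimage under $(\xi,\eta)$ is a hypersurface of $S^n$. The preimage is minimal if and only if $\cH_n[S]=0$, where $\cH_n$ is an $O(k)$-invariant quasilinear elliptic operator. As $p\to\infty$, the coefficients of $\cH_n$ converge smoothly on bounded sets to those of
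\begin{equation}\label{lim}
\cH_\infty[S]=H-\langle(2\xi,\eta),\nu\rangle .
\end{equation}
Here $\nu$ is a unit normal and $H=\operatorname{div}_S\nu$.
\end{proposition}

Thus the limit problem is that of minimal hypersurfaces for the weight $e^{-|\xi|^2-\eta^2/2}$. It has two explicit $O(d)$-invariant solutions, the hyperplane $\eta=0$ and the cylinder $|\xi|^2=(d-1)/2$. Among invariant variations the hyperplane has index one. The cylinder has index four, its Jacobi operator being $\partial_\eta^2-\eta\partial_\eta+4$. This gap produces a further solution.

\begin{proposition}\label{p:rot}
For every $d\ge2$ the equation $\cH_\infty[S]=0$ has a properly embedded, $O(d)$-invariant solution which is diffeomorphic to $\R^d$ and is not a hyperplane. Along each spherical harmonic of degree $\ell\ge3$, its Jacobi operator has a positive strict supersolution.
\end{proposition}

The degrees $\ell=1,2$ do not occur for $O(k)$-invariant functions, since the only invariant polynomials of degree at most two on $\R^d$ are combinations of $1$ and $|\xi|^2$. This lets us return to finite $n$.

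\begin{theorem}\label{main}
For every $k\ge2$ there is $p_0(k)$ with the following property. If $n=kp$ and $p\ge p_0(k)$, then \eqref{P}, \eqref{M} has a solution $\Sigma$. It is invariant under $O(k)\times O(p)$ and smoothly isotopic to an equator.
\end{theorem}

For $k=2$ the symmetry is the one used by Tomter, and the new assertion is \eqref{M}. For $k\ge3$ the reduced problem is a partial differential equation, and when $n$ is odd already \eqref{P} appears to be new. Property \eqref{M} comes from the vanishing calibrations of Lawlor \cite{La}. His criterion needs a tubular neighbourhood of width of order $1/n$, while our hypersurfaces bend only at the larger scale $1/\sqrt n$. That spheres of high dimension have Gaussian limits is of course classical.

Two limitations should be stated. We have no explicit value for $p_0(k)$. Also, Theorem \ref{main} says nothing about prime $n$, for which our method would require control of the degrees $\ell=1,2$.

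Section \ref{s:app} collects some consequences. Section \ref{s:rot} deals with the limit problem and proves Propositions \ref{p:red} and \ref{p:rot}. Theorem \ref{main} is proved in Section \ref{s:proof}. The calibration and the estimates for an exterior problem are in the Appendix. Norms of tensors are always Hilbert--Schmidt norms.

\section{Some applications}\label{s:app}

\subsection{Topologically regular singular points}
\begin{corollary}
For every sufficiently large $N$ there is a singular area-minimizing hypercone in $\R^N$ which is the image of a hyperplane under a bi-Lipschitz homeomorphism of $\R^N$. If $N-1$ is as in Theorem \ref{main}, in particular if $N$ is odd, its only singular point is the origin.
\end{corollary}
\begin{proof}
By isotopy extension, a diffeomorphism of $S^n$ maps an equator onto $\Sigma$. Its one-homogeneous extension is bi-Lipschitz. For even $N$ take $C(\Sigma)\times\R$ with $n=N-2$.
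\end{proof}

\subsection{The spherical Bernstein problem}
\begin{corollary}
The set of $n$ for which \eqref{P}, \eqref{M} has a solution has natural density one.
\end{corollary}
\begin{proof}
For every $Q$, the complement has upper density at most $\prod(1-1/q)$, the product being over the primes $q\le Q$. This tends to $0$ as $Q\to\infty$.
\end{proof}

\subsection{Other links}
The same change of variable gives minimizing cones with an isolated singularity in all large dimensions.

\begin{theorem}\label{prod}
For every $k\ge3$ there is $p_1(k)$ such that, if $q_1,\dots,q_k\ge p_1(k)$ and $N=q_1+\dots+q_k$, then $\R^N$ contains an area-minimizing hypercone with smooth link diffeomorphic to
\[
S^{k-2}\times S^{q_1-1}\times\dots\times S^{q_k-1}.
\]
These links are not isoparametric. The number of homotopy types of smooth links of minimizing hypercones in $\R^N$ grows faster than any power of $N$.
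\end{theorem}

Minimal hypersurfaces of this kind were found in some cases by ODE methods, see for example \cite{CS}. The point here is that their cones minimize area.

\begin{proof}
On the sphere $|X|^2=N$ of $\R^{q_1}\times\dots\times\R^{q_k}$ put $\xi_i=(|X_i|^2-q_i)/(2\sqrt{q_i})$. Then $\xi$ takes values in the hyperplane $\sum\sqrt{q_i}\,\xi_i=0$, which we identify with $\R^d$, where now $d=k-1$. We have $\Delta\xi_i=-2\xi_i$ and
\[
\langle\nabla\xi_i,\nabla\xi_j\rangle=\delta_{ij}\Big(1+\frac{2\xi_i}{\sqrt{q_i}}\Big)-\frac{(\sqrt{q_i}+2\xi_i)(\sqrt{q_j}+2\xi_j)}{N}.
\]
On bounded sets of $\xi$, this matrix differs from the orthogonal projection onto the hyperplane by $O((\min q_i)^{-1/2})$, and $|\nabla^2\xi_i|$ is bounded. As in the proof of Proposition \ref{p:red} below, the reduced equation converges to $H=2\langle\xi,\nu\rangle$.

The sphere $|\xi|^2=(d-1)/2$ solves this equation. Its Jacobi eigenvalues are $4-2\ell(\ell+d-2)/(d-1)$ with $\ell\ge0$, and none is zero. The implicit function theorem gives a $C^2$-close solution when $\min q_i$ is large. Its preimage is the stated product. Composing a defining function with $\xi$, we see that Lemma \ref{lawlor} applies after scaling.

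The sum of the mod $2$ Betti numbers of the product is $2^{k+1}$, while for an isoparametric hypersurface it is at most $12$ \cite{Mu}. The Poincar\'e polynomial determines the $q_i$ up to order. So for large $N$ there are at least $c(k)N^{k-1}$ homotopy types, and $k$ is arbitrary.
\end{proof}

\section{Rotational solutions}\label{s:rot}

\begin{proof}[Proof of Proposition \ref{p:red}]
For $E\in\R^d$, the function $\xi_E=\langle\xi,E\rangle=\tr(X^TEX)/(2\sqrt p)$ is a harmonic quadratic polynomial. Hence on $M_n$
\begin{equation}\label{calc}
\Delta\xi_E=-2\xi_E,\qquad
\langle\nabla\xi_E,\nabla\xi_F\rangle=\tr(EF)+\frac{2}{\sqrt p}\tr(EF\xi)-\frac4n\xi_E\xi_F .
\end{equation}
Moreover $\nabla^2\xi_E(Y,Y)=p^{-1/2}\tr(Y^TEY)-2n^{-1}\xi_E|Y|^2$, so on all of $M_n$
\begin{equation}\label{calc2}
|\nabla\xi_E|\le\sqrt k\,|E|,\qquad|\nabla^2\xi_E|\le2\sqrt k\,|E| .
\end{equation}
By \eqref{calc}, $\xi$ is a submersion over any fixed ball when $p$ is large. Its fibres are the $O(p)$-orbits.

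In the coordinates \eqref{cov} the round metric is $(n\cosh^2t)^{-1}(g_{M_n}+d\eta^2)$. So a regular level set of a function $F$ is minimal in $S^n$ if and only if, in the product metric,
\[
\frac{\Delta F}{|\nabla F|}-\frac{\langle\nabla F,\nabla|\nabla F|^2\rangle}{2|\nabla F|^3}-b_n(\eta)\frac{\partial_\eta F}{|\nabla F|}=0,\qquad b_n(\eta)=\frac{n-1}{\sqrt n}\tanh\frac\eta{\sqrt n}.
\]
For $F=F(\xi,\eta)$, \eqref{calc} expresses every term as a function of $(\xi,\eta)$. This defines $\cH_n$, and letting $p\to\infty$ gives \eqref{lim}.
\end{proof}

Let $\rho=|\xi|$. An $O(d)$-invariant solution of $\cH_\infty[S]=0$ is generated by a curve, parametrized by arclength $s$, such that
\begin{equation}\label{ode}
\rho'=\cos\alpha,\qquad\eta'=\sin\alpha,\qquad\alpha'=a(\rho)\sin\alpha-\eta\cos\alpha,\qquad a(\rho)=2\rho-\frac{d-1}\rho .
\end{equation}
The function $a$ is concave and vanishes at $\rho_0=\sqrt{(d-1)/2}$. It satisfies $a_\rho>2$ and $a_\rho(\rho_0)=4$. Let $w$ be the multiple of $\rho^{d-1}e^{-\rho^2}$ with $w(\rho_0)=\max w=1$, so that $w_\rho=-aw$. Put $J=w\sin\alpha$ and $\kappa=\alpha'$. Differentiation gives
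\begin{align}
J'&=-w\,\eta\cos^2\alpha,\label{J}\\
\kappa'&=(a\cos\alpha+\eta\sin\alpha)\kappa+(a_\rho-1)\sin\alpha\cos\alpha .\label{kappa}
\end{align}

For $h\ge0$ there is a unique solution leaving the axis at $(0,-h)$ with $\alpha=0$. It generates a smooth hypersurface, depends smoothly on $h$, and has $\kappa(0)=h/d$. For $h>0$, let $\gamma_h$ be its maximal initial arc on which $\rho>0$ and $0<\alpha<\pi$. This arc is a graph $\rho=f(\eta)$, with
\begin{equation}\label{graph}
f_{\eta\eta}=(1+f_\eta^2)\big(\eta f_\eta-a(f)\big).
\end{equation}
Since $J$ increases while $\eta<0$, the arc reaches $\eta=0$. The value $J_0(h)>0$ of $J$ there is continuous in $h$.

A \emph{turning point} is a point of $\gamma_h$ with $\alpha=\pi/2$. At such a point $\alpha'=a(\rho)\ne0$, since $\gamma_h$ is not the line $\rho=\rho_0$. So the turning points $(\rho_i,\eta_i)$, $i\ge1$, are alternately maxima of $\rho$ above $\rho_0$ and minima below $\rho_0$, starting with a maximum.

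Let $\cT$ be the open set of $h$ with at least two turning points. We split it according to what happens after the second one:
\begin{itemize}
\item $h\in\cA$ if there is a third turning point;
\item $h\in\cB$ if instead $\alpha$ reaches $0$;
\item $h\in\cS$ if $0<\alpha<\pi/2$ for all later $s$.
\end{itemize}
The set $\cA$ is open. So is $\cB$, because $\alpha'=-\eta<0$ when $\alpha$ reaches $0$.

\begin{lemma}\label{l:rho1}
If $h\in\cT$, then $\rho_1^2<d+2$. In particular, small values of $h$ are not in $\cT$.
\end{lemma}
\begin{proof}
Both arcs adjacent to the first turning point descend to $\rho_0$. The system is invariant under $(s,\eta,\alpha)\mapsto(-s,-\eta,\pi-\alpha)$. So we may assume $\eta_1\ge0$ and use the arc on which $\eta\ge\eta_1$ and $\rho\ge\rho_0$.

Put $\theta=\alpha-\pi/2$, $a_1=a(\rho_1)$, $w_1=w(\rho_1)$ and $D=\rho_1-\rho_0$, so that $D\le a_1/2$. On the arc $d\theta=a\,d\eta+\eta\,|d\rho|$, hence $\theta\le\frac32a_1\eta$. By \eqref{J},
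\[
w\cos\theta\le w_1,\qquad w_1\ge\int_{\rho_0}^{\rho_1}w\,\eta\sin\theta\,d\rho .
\]
Since $\theta\sin\theta\ge\frac\pi2(1-\cos\theta)$ on $[0,\pi/2]$, we get
\begin{equation}\label{e:w1}
\frac32a_1w_1\ge\frac\pi2\int_{\rho_0}^{\rho_1}(w-w_1)\,d\rho .
\end{equation}

Suppose $\rho_1^2\ge d+2=2\rho_0^2+3$. Then $D\ge\sqrt{3/2}$ and $a_1\ge(d+5)/\sqrt{d+2}\ge7/2$. By concavity of $a$,
\[
w_1\le e^{-a_1D/2}\le e^{-0.61a_1},\qquad w(\rho_0+x)\ge e^{-2x^2}\quad(x\ge0).
\]
Restricting the integral in \eqref{e:w1} to $[\rho_0,\rho_0+1]$ gives
\[
\Big(\frac32a_1+\frac\pi2\Big)e^{-0.61a_1}\ge\frac\pi2\int_0^1e^{-2x^2}dx>0.92 .
\]
For $a_1\ge7/2$ the left side is decreasing and less than $0.81$, a contradiction.

As $h\to0$ the solution tends to the line $\eta=0$, so it has no turning point with $\rho^2\le d+2$.
\end{proof}

\begin{lemma}\label{l:large}
All large values of $h$ are in $\cA$.
\end{lemma}
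\begin{proof}
By \eqref{kappa}, $\kappa>0$ up to the first turning point, so $f$ is concave there. While $f<\rho_0$ and $\eta<0$, this gives $|\eta|f_\eta>|a(f)|\ge2(\rho_0-f)$. Hence $\rho_0-f\le\rho_0\eta^2/h^2$, and $f$ first reaches $\rho_0$ at some $\eta_*\le0$, with angle $\alpha_*$.

If $\eta_*\ge-h/2$, concavity gives $\cot\alpha_*\le2\rho_0/h$. If $\eta_*<-h/2$, then on $[\rho_0/2,\rho_0]$
\[
\frac{d\alpha}{d\rho}\ge\frac h2-|a(\rho_0/2)|\tan\alpha_* ,
\]
while $\alpha$ varies by at most $\pi/2$. In both cases $\alpha_*\to\pi/2$ as $h\to\infty$. Since $J$ increases up to $\eta=0$, we get $J_0(h)\to1$. This means $(f,f_\eta)(0)\to(\rho_0,0)$.

By \eqref{graph}, after normalization and along subsequences, $f-\rho_0$ converges in $C^2_{\rm loc}(\R)$ to a nontrivial solution of $\varphi_{\eta\eta}-\eta\varphi_\eta+4\varphi=0$. Its derivative $z=\varphi_\eta$ is a nontrivial solution of $z_{\eta\eta}-\eta z_\eta+3z=0$, an equation also solved by $P=\eta^3-3\eta$. Either $z$ is a multiple of $P$, or $(z/P)_\eta=c\,e^{\eta^2/2}/P^2$ with $c\ne0$. In the second case $z$ vanishes in each of the four intervals where $P\neq0$. So $z$ has at least three simple zeros, and $\gamma_h$ has at least three turning points for large $h$.
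\end{proof}

\begin{lemma}\label{l:S}
There are $0<h_1\le h_2$ such that $[h_1,h_2]\subset\cS$, $h_1$ is a limit from the left of points of $\cB$, and $h_2$ is a limit from the right of points of $\cA$.
\end{lemma}
\begin{proof}
Let $(h_0,\infty)$ be the unbounded component of $\cT$. By Lemma \ref{l:rho1}, $h_0>0$. We claim that this interval meets $\cB$. Otherwise take $h\downarrow h_0$ with $h\in\cA\cup\cS$.

First, $\eta_2<6$. Indeed, after the second turning point $q=\cot\alpha$ satisfies $q_\rho=(1+q^2)(\eta-a/q)$. If $\eta_2\ge6$, the inequality $q>\rho-\rho_0$ is preserved, and it gives $a/q\le4$. Then $q_\rho\ge2(1+q^2)$, so $q$ blows up and $h\in\cB$.

Next suppose $\eta_2>0$. Up to the second turning point, $\rho$ takes each value at most twice, so \eqref{J} gives
\[
w(\rho_2)\ge J_0(h)-2\eta_2\int_0^\infty w\,d\rho .
\]
After that point $\alpha$ decreases as long as $\rho\le\rho_0$, so the curve reaches $\rho_0$, with $J>0$. On this arc $w\cos\alpha\ge w-J\ge w-w(\rho_2)$, and \eqref{J} gives
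\[
w(\rho_2)\ge\eta_2\int_{\rho_2}^{\rho_0}\big(w-w(\rho_2)\big)\,d\rho .
\]
If $w(\rho_2)\to0$, the second inequality gives $\eta_2\to0$, which contradicts the first. Hence $J\ge c>0$ between $\eta=0$ and the second turning point.

The arcs in $\{\eta\le0\}$ depend continuously on $h$. Therefore the arcs up to the second turning point have bounded length and converge to an arc of $\gamma_{h_0}$. Its two limiting turning points are distinct, because $\rho_1\ge\rho_0\ge\rho_2$ and no turning point has $\rho=\rho_0$. So $h_0\in\cT$, a contradiction.

Now take $h_1=\sup(\cB\cap(h_0,\infty))$, which is finite by Lemma \ref{l:large}, and $h_2=\inf(\cA\cap(h_1,\infty))$. The conclusion follows because $\cA$ and $\cB$ are open and disjoint.
\end{proof}

We turn to the linearization. For a spherical harmonic $Y$ of degree $\ell$ on $S^{d-1}$, the Jacobi operator of \eqref{lim} maps the normal variation $\varphi(s)Y$ to $(L_\ell\varphi)Y$, where $L_\ell=L_0-\ell(\ell+d-2)\rho^{-2}$ and
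\[
L_0\varphi=\varphi''-(a\cos\alpha+\eta\sin\alpha)\varphi'+\big(\kappa^2+a_\rho\sin^2\alpha+\cos^2\alpha\big)\varphi .
\]
The differentiated equation \eqref{kappa} gives
\begin{equation}\label{eig}
L_0(\sin\alpha)=a_\rho\sin\alpha,\qquad L_0(\rho\sin\alpha)=\frac{2(d-1)}\rho\sin\alpha+2\kappa\cos^2\alpha .
\end{equation}
The first identity says that $L_1\sin\alpha=2\sin\alpha$. It plays the role that the derivative of the radial solution plays in \cite{AG}.

\begin{lemma}\label{l:end}
Let $h\in\cS$.
\begin{enumerate}
\item[(i)] After the second turning point $\kappa<0$, and $\gamma_h$ is an increasing graph $\eta=u_h(\rho)$ over $(\rho_2,\infty)$. For $\rho\ge2\sqrt d$ we have $0<u_h\le C\rho^{2/3}$, uniformly for $h\in[h_1,h_2]$.
\item[(ii)] Let $Z=\rho_2\sin\alpha$ before the second turning point and $Z=\rho\sin\alpha$ after it. Then $Z$ is positive, $C^1$ and piecewise smooth, and $L_\ell Z<0$ for all $\ell\ge3$.
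\item[(iii)] If $\ell\ge3$ and $\varphi Y\not\equiv0$ is a Jacobi field of class $C^2$ up to the axis, then $|\varphi/Z|$ is strictly increasing in $s$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) At the second turning point $\kappa<0$. If $\kappa$ vanished later, then by \eqref{kappa} it would be positive from then on. So $\alpha$ would increase and $\eta\to\infty$. By \eqref{ode} this forces $\rho>\rho_0$ eventually. Then $\kappa$ is increasing by \eqref{kappa} and $\alpha$ is unbounded, which is impossible.

Thus $\kappa<0$, so $\rho\to\infty$ and $a\,\partial_\rho u_h<u_h$. The bounds follow since $a\ge\frac32\rho$ for $\rho\ge2\sqrt d$.

(ii) The function $Z$ is $C^1$ because $\rho'=0$ at the junction. We use \eqref{eig} and $\ell(\ell+d-2)\ge3(d+1)$. Before the junction, Lemma \ref{l:rho1} gives
\[
L_\ell Z\le\Big(2-\frac{2(d+2)}{\rho^2}\Big)Z<0 .
\]
After it, $\kappa<0$ gives $L_\ell Z\le-(d+5)\rho^{-1}\sin\alpha<0$.

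(iii) Put $r=\varphi/Z$ and $\omega=we^{-\eta^2/2}$. Near the axis $\varphi=O(s^2)$, $\varphi'=O(s)$ and $Z\sim cs$. So $\omega Z^2rr'\to0$ as $s\to0$, and
\[
(\omega Z^2rr')'=\omega Z^2r'^2-\omega Z(L_\ell Z)r^2>0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:rot}]
Take $h\in[h_1,h_2]$ and apply Lemma \ref{l:end}. The curve $\gamma_h$ is embedded because $\eta$ increases along it.
\end{proof}

\section{Proof of the existence result}\label{s:proof}

We solve the problem separately in $\{\rho>R\}$ and in $\{\rho<R+1\}$, and match the two solutions. All functions in this section are invariant under $O(k)\times O(p)$, so they are $O(k)$-invariant functions of $\xi$. We write $S_R=\{|\xi|=R\}\subset\R^d$ and $\Omega_n=\{X\in M_n:\rho>R\}$. The value $n=\infty$ is allowed. In that case $M_\infty=\R^d$, $b_\infty(\eta)=\eta$, and $\Delta$ stands for $\Delta-2\xi\cdot\nabla$.

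A graph $\eta=u$ is minimal if and only if
\begin{equation}\label{ext}
\Delta u-\frac{\nabla^2u(\nabla u,\nabla u)}{1+|\nabla u|^2}+b_n(u)=0 .
\end{equation}
Let $\mathcal G$ be the set of invariant $g\in C^{2,1/2}(S_R)$ such that $0\le g\le\mu R$ and $\|g-\bar g\|_{C^{2,1/2}}\le\mu$, where $\bar g$ is the mean of $g$. The next lemma is proved in the Appendix.

\begin{lemma}\label{l:ext}
There are $\mu,R_1,C>0$, depending only on $k$, with the following property. Let $R\ge R_1$, and let $n$ be large, depending on $R$, or infinite. Then for every $g\in\mathcal G$, equation \eqref{ext} has a solution $u=\cE_ng$ in $\Omega_n$ with boundary value $g$, such that
\begin{equation}\label{bounds}
0\le u\le\min\{\mu\rho,\sqrt n\},\qquad|\nabla u|\le C\mu,\qquad|\nabla^2u|\le C\mu R .
\end{equation}
Moreover:
\begin{enumerate}
\item[(i)] The difference between $u$ and any other solution on a subdomain solves a linear elliptic equation for which $\rho$ and $\rho^2$ are strict supersolutions. They are also strict supersolutions of the linearization at $u$.
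\item[(ii)] $|\cE_ng_1-\cE_ng_2|\le\|g_1-g_2\|_\infty\,\rho/R$.
\item[(iii)] If $n\to\infty$ and $g_n\to g$ uniformly, with $g_n,g\in\mathcal G$, then $\cE_ng_n\to\cE_\infty g$ smoothly on compact subsets of $\{|\xi|>R\}$. If $g$ is constant, $\cE_\infty g$ is radial.
\end{enumerate}
\end{lemma}

By Lemma \ref{l:end}(i) we can fix $R\ge\max\{R_1,2\sqrt d+2\}$ such that $u_h(R)<\mu R/2$ for all $h\in[h_1,h_2]$. Let $I=[h_-,h_+]\supset[h_1,h_2]$, with $h_-\in\cB$ and $h_+\in\cA$. We take $h_\pm$ so close to $[h_1,h_2]$ that, for all $h\in I$:
\begin{itemize}
\item $\gamma_h$ reaches $\rho=R+1$ after exactly two turning points;
\item over $[R-1,R+1]$ this initial arc is a graph $u_h$, with $0<u_h(R)<\mu R/2$.
\end{itemize}

Let $D_h$ be the disk generated by this arc. Choose an $O(d)$-equivariant vector field $V_h$ transversal to $D_h$, smooth in $h$, and equal to $\partial_\eta$ where $\rho\ge R-1$. Let $\Pi$ denote subtraction of the mean on $S_{R+1}$. Let $\mathcal Y$ be the space of invariant functions in $C^{2,1/2}(S_{R+1})$ with mean zero. Its elements involve only harmonics of degree $\ell\ge3$.

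\begin{lemma}\label{l:int}
Let $h_\pm$ be close enough to $[h_1,h_2]$. For $h\in I$, small $\psi\in\mathcal Y$, and $n$ large or infinite, there is a unique small invariant $\phi=\phi_n(h,\psi)\in C^{2,1/2}(D_h)$ such that
\[
\cH_n[D_h+\phi V_h]=0,\qquad\Pi\phi|_{\partial D_h}=\psi,\qquad\phi=0\ \text{ on the axis}.
\]
The maps $\phi_n$ are continuous and converge uniformly to $\phi_\infty$, and $\|\phi_\infty(h,\psi)\|\le C\|\psi\|$.
\end{lemma}
\begin{proof}
Let $n=\infty$ and $h\in[h_1,h_2]$. The linearization at $\phi=0$ is a finite rank perturbation of a Dirichlet problem, so it is Fredholm of index zero. Take an element of its kernel. The radial part is a regular solution of an ODE and vanishes on the axis, so it is zero. The components of degree $\ell\ge3$ vanish on $\partial D_h$, so they are zero by Lemma \ref{l:end}(iii).

The linearization is therefore invertible, also for nearby $h$. We conclude by Proposition \ref{p:red} and the implicit function theorem.
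\end{proof}

Over $R-1\le\rho\le R+1$, the surface in Lemma \ref{l:int} is a graph $u^{\rm in}$. For $\psi$ small and $n$ large, $u^{\rm in}|_{S_R}\in\mathcal G$. We put
\[
u^{\rm ex}=\cE_n(u^{\rm in}|_{S_R}),\qquad\lambda_n(h,\psi)=\text{the mean of }u^{\rm in}-u^{\rm ex}\text{ on }S_{R+1}.
\]

\begin{lemma}\label{l:sign}
We have $\lambda_\infty(h_-,0)<0<\lambda_\infty(h_+,0)$. If $\lambda_\infty(h,0)=0$, then $h\in\cS$ and $u^{\rm ex}=u_h$.
\end{lemma}
\begin{proof}
Here $u^{\rm ex}\ge0$ is radial. Let $\hat\alpha$ be its angle. By \eqref{J}, $w\sin\hat\alpha$ is nonincreasing, and it tends to $0$ at infinity. Since $u^{\rm ex}(R)>0$, it follows that $0<\hat\alpha<\pi/2$.

Put $v=u_h-u^{\rm ex}$, $\theta=\alpha-\hat\alpha$ and $z=\tan\alpha-\tan\hat\alpha$. As long as $\gamma_h$ is a graph over $\rho$,
\[
v_\rho=z,\qquad\theta_\rho=az-v,\qquad v(R)=0 .
\]
The function $z$ has the sign of $\theta$, and $|z|\ge|\theta|$. Also $a>2$.

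If $\theta(R)>0$, the inequalities $\theta>v>0$ hold for $\rho>R$, because $(\theta-v)_\rho\ge(a-2)v>0$ at a first contact point. Then $\lambda_\infty(h,0)>0$ and $\alpha>\hat\alpha>0$, so $h\notin\cB$. In the same way, $\theta(R)<0$ gives $\lambda_\infty(h,0)<0$ and $h\notin\cA$. If $\theta(R)=0$, the two curves coincide and $h\in\cS$.
\end{proof}

\begin{proposition}\label{p:match}
For every small $\delta>0$ and all large $n$ there are $h\in I$ and $\psi\in\mathcal Y$, with $\|\psi\|<\delta$, such that $u^{\rm in}=u^{\rm ex}$ in $R\le\rho\le R+1$.
\end{proposition}
\begin{proof}
For $\tau\in[0,1]$ consider, on the closure of $U=(h_-,h_+)\times\{\|\psi\|<\delta\}$, the map
\[
\mathcal F_n^\tau(h,\psi)=\big(\lambda_n(h,\psi),\ \psi-\tau\,\Pi u^{\rm ex}|_{S_{R+1}}\big).
\]
By Lemma \ref{l:ext}(ii) and interior estimates, it is a continuous compact perturbation of the identity. We claim that, for small $\delta$, $\mathcal F^\tau_\infty$ has no zero on $\partial U$. On the faces $h=h_\pm$ this follows from Lemma \ref{l:sign} and continuity.

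Suppose there are zeros $(h_j,\psi_j)$, with parameters $\tau_j$, such that $0<\varepsilon_j=\|\psi_j\|\to0$. We may assume $h_j\to h$ and $\tau_j\to\tau$. Then $\lambda_\infty(h,0)=0$, so $h\in\cS$. The functions
\[
\phi_\infty(h_j,\psi_j)/\varepsilon_j\qquad\text{and}\qquad v_j=\big(u_j^{\rm ex}-\cE_\infty(u_{h_j}(R))\big)/\varepsilon_j
\]
are bounded in $C^{2,1/2}$ and by $C\rho$, respectively. By Schauder estimates, a subsequence converges to solutions $\phi$ and $v$ of the linearized equations, with $\phi=v$ on $S_R$. Since $\psi_j/\varepsilon_j=\tau_j\Pi v_j|_{S_{R+1}}$ converges in $\mathcal Y$, we have $\Pi\phi=\tau\Pi v\ne0$ on $S_{R+1}$.

Choose a harmonic $Y$, of degree $\ell\ge3$, along which $\phi|_{S_{R+1}}$ has a nonzero component. Take the $Y$-components of the normal variations given by $\phi$ and $v$, and divide them by $Z$. Call the quotients $r$ and $\tilde r$. Then
\[
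r(R)=\tilde r(R),\qquad r(R+1)=\tau\tilde r(R+1),\qquad|r(R)|<|r(R+1)|,
\]
the last inequality by Lemma \ref{l:end}(iii).

On $[R,\infty)$, both $Z/\cos\alpha$ and $\rho^2$ are positive supersolutions of the equation for the $Y$-component $v_Y$ of $v$. Since $v_Y=O(\rho)$, the maximum principle gives
\[
|v_Y|\le|\tilde r(R)|\,Z/\cos\alpha+\varepsilon\rho^2\qquad\text{for every }\varepsilon>0 .
\]
Hence $|\tilde r(R+1)|\le|\tilde r(R)|$, a contradiction. The claim follows.

Fix such a $\delta$. For large $n$, $\mathcal F_n^\tau$ has no zero on $\partial U$ either. Indeed, the $\psi$-components of such zeros would be precompact in $\mathcal Y$, and by Lemmas \ref{l:ext}(iii) and \ref{l:int} a limit would be a zero of some $\mathcal F_\infty^\tau$ on $\partial U$.

The Leray--Schauder degree of $\mathcal F_n^1$ on $U$ thus equals that of $\mathcal F_n^0$. This is $1$, because $\lambda_n(h_-,0)<0<\lambda_n(h_+,0)$ for large $n$. At a zero of $\mathcal F_n^1$, the functions $u^{\rm in}$ and $u^{\rm ex}$ agree on $S_R$ and on $S_{R+1}$. By Lemma \ref{l:ext}(i) they agree in between.
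\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a small $\delta$ and apply Proposition \ref{p:match}. The preimage of $D_h+\phi V_h$ and the graph of $u^{\rm ex}$ form a closed, embedded, invariant minimal hypersurface $\Sigma\subset S^n$. The only invariant equator is $\{\eta=0\}$, and $\Sigma$ has points with $\eta=-h\neq0$. So $\Sigma$ is not an equator.

Next we describe the isotopy. First deform $\phi$ to zero in $\{\rho\le R-1\}$, using a cutoff in the region where the surface is a graph. Then deform the profile $\rho=f(\eta)$ there, linearly, into an increasing function which agrees with $f$ near both ends. These isotopies lift, because $\xi$ is a proper submersion over the ball. The result is a graph over $M_n$, which is isotopic to the equator. This proves \eqref{P}.

It remains to check the hypothesis of Lemma \ref{lawlor}. There is $c>0$, independent of $n$, such that in each ball of radius $c$ of $M_n\times\R$ centred on $\Sigma$, the hypersurface is the zero set of a function $F$ with
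\[
c\le|\nabla F|\le1/c,\qquad|\nabla^2F|\le1/c .
\]
If the centre has $\rho\ge R+\frac12$, take $F=\eta-u^{\rm ex}$ and use \eqref{bounds}. Otherwise take $F=F(\xi,\eta)$, a defining function of $D_h+\phi V_h$. These disks are $C^2$-close to a compact family of embedded disks, so the bounds follow from \eqref{calc} and \eqref{calc2}.

Finally, $|t|\le1$ on $\Sigma$ and $|\nabla\log\cosh t|\le n^{-1/2}$. So the conformal change to the metric $\cosh^{-2}t\,(g_{M_n}+d\eta^2)$ changes $\nabla^2F$ by a tensor of norm at most $3|\nabla F|$, and norms by bounded factors. After scaling by $n^{-1/2}$, Lemma \ref{lawlor} gives \eqref{M} for large $n$.
\end{proof}

\section{Appendix}

The first lemma is a form of Lawlor's curvature criterion \cite{La}, and the calibration is his. We include the proof, which is short in large dimension.

\begin{lemma}\label{lawlor}
For every $c>0$ there is $m_0$ with the following property. Let $m\ge m_0$ and let $\Sigma\subset S^m$ be a closed embedded minimal hypersurface. Suppose that, in the ball of radius $c/\sqrt m$ about any $x\in\Sigma$, $\Sigma$ is the zero set of a function $F$ with $|\nabla F(x)|=1$ and $|\nabla^2F|\le\sqrt m/c$. Then $C(\Sigma)$ is area-minimizing.
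\end{lemma}
\begin{proof}
Let $A$ be the second fundamental form of $\Sigma$. There is $\Lambda=C(c)\sqrt m$ such that
\[
|A|\le\Lambda,\qquad|\langle x',\nu(x)\rangle|\le\Lambda|x'-x|^2\qquad\text{for all }x,x'\in\Sigma .
\]
The second bound follows from Taylor's formula if $x'$ is in the ball about $x$, and from $|\langle x',\nu(x)\rangle|\le|x'-x|$ otherwise. Take $m\ge50$ so large that $\Lambda\le m/10$.

For $|\tan\theta|<1/(2\Lambda)$, the second bound shows that $x$ is the unique point of $\Sigma$ nearest to $x\cos\theta+\nu(x)\sin\theta$. So the signed distance $\theta$ and the nearest point projection $\pi$ are smooth on $\{|\theta|\le\sqrt8/m\}$. Let $\kappa_i$ be the principal curvatures. There $|\kappa_i\tan\theta|\le1/2$. Using $\sum\kappa_i=0$ and $\log(1-y)\ge-y-y^2$ for $|y|\le1/2$, we see that the Jacobian $D=\prod_i(\cos\theta-\kappa_i\sin\theta)$ satisfies
\[
D^2\ge1-2(m+\Lambda^2)\tan^2\theta\ge1-\frac{m^2\theta^2}{16}.
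\]

Let $G(\theta)=(1-m^2\theta^2/8)_+$, and extend $\theta$ and $\pi$ as $0$-homogeneous maps. With $r=|x|$, the form
\[
\omega=m^{-1}r^mG(\theta)\,\pi^*\mathrm{vol}_\Sigma,
\]
extended by zero, is locally Lipschitz on $\R^{m+1}$. Where $G>0$,
\[
D^2|d\omega|^2=G^2+\frac{G'^2}{m^2}=1-\frac{3m^2\theta^2}{16}+\frac{m^4\theta^4}{64}\le1-\frac{m^2\theta^2}{16}.
\]
So $|d\omega|\le1$ almost everywhere. Also $d\omega$ is continuous near $C(\Sigma)\setminus\{0\}$ and restricts there to the volume form.

The mollifications $d\omega_\varepsilon$ are smooth exact forms of norm at most one. Let $C_1$ be the part of the cone in the unit ball. If $T$ is a compactly supported current with $\partial T=\partial C_1$, then
\[
\mathbf M(T)\ge T(d\omega_\varepsilon)=C_1(d\omega_\varepsilon)\to\mathbf M(C_1).\qedhere
\]
\end{proof}

We end with the exterior problem. The difficulty is to keep the constants independent of $n$, so the global estimates use only the maximum principle. The quotient in Step 3 is a device familiar from the work of Ecker and Huisken \cite{EH}.

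\begin{proof}[Proof of Lemma \ref{l:ext}]
Constants $C$ depend only on $k$. We choose $\mu$ small, then $R\ge1/\mu$ large, then $n\ge R^2$ large. By \eqref{calc} and \eqref{calc2},
\[
|\nabla\rho|+|\nabla^2\rho|+|\Delta\rho+2\rho|\le C\qquad\text{on }\{\rho\ge1\}.
\]
Let $n$ be finite and let $u\in C^{2,1/2}(\overline{\Omega}_n)$ be an invariant solution with boundary value $g\in\mathcal G$. Put $W=\sqrt{1+|\nabla u|^2}$ and $\mathcal Lv=\Delta v-W^{-2}\nabla^2v(\nabla u,\nabla u)$.

\emph{Step 1: height and boundary gradient.} We have $\mathcal Lu+cu=0$ with $0<c\le1$, and $\mathcal L\rho\le-2\rho+C$. So $\rho$ is a strict supersolution of $\mathcal L+c$, and the maximum principle gives $0\le u\le\mu\rho$.

Extend $g$ to a function $\tilde g$ which equals $\bar g$ for $\rho\ge R+1$ and has $\|\tilde g-\bar g\|_{C^{2,1/2}}\le C\mu$. Then $|\mathcal L(u-\tilde g)|\le C\mu\rho$. Hence $|u-\tilde g|\le C\mu(\rho-R)$, and $|\nabla u|\le C\mu$ on $\partial\Omega_n$.

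\emph{Step 2: gradient.} The last coordinate of the unit normal to the graph in $S^n$ is $\zeta=1/(W\cosh t)>0$. On the graph it satisfies $\Delta\zeta=-|A|^2\zeta$, so its minimum is attained on the boundary. There $t\le\mu R/\sqrt n\le\mu$. Hence $W\cosh t\le1+C\mu^2$ everywhere. This gives $|\nabla u|\le C\mu$ and $t\le1$.

\emph{Step 3: second derivatives.} Near $S_R$, \eqref{ext} is a uniformly elliptic equation in $\R^d$, with first order coefficients of size $R$. For $\xi_0\in S_R$ consider $R\,(u(\xi_0+x/R)-u(\xi_0))$. It solves an equation with bounded coefficients. Its gradient, right-hand side and boundary data are of size $C\mu$. The boundary H\"older estimate for the gradient and the Schauder estimates \cite[Chapters 13 and 6]{GT} bound its $C^2$ norm by $C\mu$. With \eqref{calc2}, this gives $|\nabla^2u|\le C\mu R$ on $\partial\Omega_n$.

Simons' identity \cite{S} and Kato's inequality give $\Delta|A|\ge-|A|^3$ where $A\ne0$. Therefore
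\[
\operatorname{div}\big(\zeta^2\nabla(|A|/\zeta)\big)\ge0 ,
\]
and $|A|/\zeta$ attains its maximum on the boundary. Let $A_0$ be the second fundamental form in the product metric, so that $|A_0|$ is comparable with $|\nabla^2u|$. The conformal change formula gives
\[
\Big|\frac{|A|}{\sqrt n\cosh t}-|A_0|\Big|\le1 .
\]
Hence $|\nabla^2u|\le C\mu R$ in $\Omega_n$, and \eqref{bounds} holds.

\emph{Step 4: comparison.} If $u_1$ is another solution, then $v=u_1-u$ satisfies
\[
\mathcal L_1v+\langle\beta,\nabla v\rangle+cv=0,\qquad|\beta|\le C|\nabla^2u|\le C\mu R,\qquad0\le c\le1,
\]
where $\mathcal L_1$ is formed with $\nabla u_1$. The linearized equation has the same form. Applied to $\rho$ and $\rho^2$, this operator gives at most
\[
-\rho+C+C\mu R\qquad\text{and}\qquad-3\rho^2+C\rho+C\mu R\rho ,
\]
respectively. Both are negative for $\rho\ge R$. This proves (i), (ii), uniqueness, and the invertibility of the linearized Dirichlet problem. Existence follows by the continuity method in the class of invariant functions, along the data $\tau g$ with $0\le\tau\le1$.

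\emph{Step 5: the limit.} Let $n\to\infty$ and $g_n\to g$. By \eqref{bounds} and interior estimates in $\R^d$, a subsequence of $\cE_ng_n$ converges to a solution for $n=\infty$, with boundary value $g$ and the bounds \eqref{bounds}. Step 4 applies to such solutions. They are $O(\rho)$, so adding $\varepsilon\rho^2$ to the barrier gives (ii) and uniqueness. This defines $\cE_\infty$ and proves (iii).
\end{proof}

\end{document}
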